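\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\epsilon}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\pg}{\mathsf{g}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bj}{\mathbf{j}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Resonance windows]{Resonance windows for the sine-Gordon equation in the quarter plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A soliton that hits a non-integrable boundary may bounce several times before it leaves. Numerical experiments indicate that the initial velocities giving a prescribed number of bounces form a nested hierarchy of windows. We prove that such a hierarchy exists for the sine-Gordon equation in the quarter plane with the Robin condition $u_x(0,t)=\epsilon u(0,t)$. For small $\epsilon>0$ and an incoming breather whose frequency lies outside a discrete set, infinitely many two-bounce windows accumulate at a critical velocity, each of them is accompanied by infinitely many three-bounce windows, and so on to a depth of order $\epsilon^{-1/2}$. The result holds for the full equation, radiation included, and for all times. The proof follows the half-line nonlinear Fourier transform of the solution in time, and rests on a monotonicity formula for its argument at one point near the spectral threshold.
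\end{abstract}

\maketitle

\noindent{\small{\sc AMS Subject Classification (2020)}: 35Q51, 37K15, 37K40, 35B40.}

\noindent{\small{\sc Keywords}: Sine-Gordon equation, initial-boundary value problem, Robin condition, breather, resonance window, chaotic scattering, nonlinear Fourier transform.}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The solitons of an \emph{integrable} equation come out of a collision with their speeds intact. If integrability is broken, even slightly, the outcome can depend on the initial speed in a far more intricate way. A slow soliton may fail to get away after the first impact, fall back, and leave only after a second or later impact. For kinks of the $\phi^4$ model, Campbell, Schonfeld, and Wingate \cite{CSW} found numerically that the speeds leading to escape after two impacts form a sequence of intervals, called \emph{resonance windows}. Anninos, Oliveira, and Matzner \cite{AOM} observed that these windows are flanked by similar sequences of three-bounce windows, and that the pattern repeats. Related structures appear when a sine-Gordon kink meets an impurity \cite{KFV} and when two breathers collide in a weakly discrete chain \cite{DKS}.

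A boundary is a natural place to study this phenomenon, because it can break integrability at a single point. Fokas and Its \cite{FI} related the sine-Gordon equation in the quarter plane $\{x\ge0,\ t\ge0\}$ to a Riemann--Hilbert problem. Huang and Lenells analyzed the underlying nonlinear Fourier transforms \cite{HL} and derived the long-time asymptotics \cite{HL2}. This theory takes both $u(0,t)$ and $u_x(0,t)$ as input, whereas a well-posed problem prescribes only one relation between them. How the unknown boundary value depends on the data is its central difficulty. For a Robin condition, the computations of Arthur, Dorey, and Parini \cite{ADP} show a fractal-looking dependence, which they trace to a breather that returns to the boundary and collides with it again. Reviewing these computations, Antonopoulou and Kamvissis \cite{AK} ask whether initial-boundary value problems with a Lax pair can display true self-similar behavior.

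In this paper we prove that they can, for the problem
\begin{equation}\label{sg}
u_{tt}-u_{xx}+\sin u=0\quad (x>0,\ t>0),\qquad u_x(0,t)=\eps\,u(0,t),
\end{equation}
with $\eps>0$ small. The initial data are those of a breather of frequency $\omega$ which starts far from the boundary and approaches it with speed $v\le\sqrt\eps$. Our results are the following.

\begin{itemize}
\item Theorem \ref{tth} gives three exact identities for the time evolution of the half-line nonlinear Fourier transform of the solution.
\item Theorems \ref{Kth} and \ref{Mth} describe a collision in the limit $\eps\to0$, and show that it can either raise or lower the translational energy of the breather, depending on its phase.
\item Theorem \ref{mapth} splits the evolution into collisions and flights, with estimates that do not depend on the duration of the flights.
\item Theorem \ref{mainth} is the main result. There is an interval of speeds $v$ for which the breather bounces exactly once and escapes. There are infinitely many two-bounce windows accumulating at a critical speed. Each of them comes with its own critical speed, at which infinitely many three-bounce windows accumulate, and this continues through at least $c\,\eps^{-1/2}$ generations.
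\end{itemize}

The existing explanations of resonance windows replace the field by a few collective coordinates. The resulting ordinary differential equations have been studied by phase space methods \cite{GHW}, by separatrix maps \cite{GH,ZHY}, and rigorously in \cite{GGS}. For the impurity equation itself, well-posedness and the stability of static states were treated only recently \cite{MP}. Single collisions in non-integrable equations have been described rigorously, notably in \cite{MM}, and homoclinic or chaotic-like orbits are known for certain equations on compact domains \cite{SZ,GGMP}. We know of no earlier proof of multi-bounce windows for a partial differential equation. The new points are these:
\begin{enumerate}[$(a)$]
\item We control the radiation for arbitrarily long times. This is unavoidable, since the flight between two bounces lasts longer and longer as the windows accumulate. The control comes from a monotonicity formula: at one point $k_\eps$ near $k=1$, the argument of a component of the transform decreases at a rate comparable to $u(0,t)^2$.
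\item We measure \eqref{sg} against the integrable condition $u_x=2\eps\sin(u/2)$ of Ghoshal and Zamolodchikov \cite{GZ}. The two conditions differ by a term that is cubic in $u(0,t)$, and by $(a)$ this term is integrable in time over every flight.
\item We conclude that the unknown boundary value, as a function on $0\le t<\infty$, depends discontinuously on the initial data (Corollary \ref{cor}).
\end{enumerate}
Several ingredients are classical. Following the spectral data under a perturbation is the basis of soliton perturbation theory \cite{KN}. Combinations such as our function $\Delta$ are familiar from integrable boundary conditions \cite{S,F}. The final winding argument is modeled on the analysis of parabolic orbits in the Sitnikov problem \cite{M}, and our collision formula is a separatrix map of the kind used in \cite{GH,ZHY}.

The result is perturbative. It concerns an incoming breather and small $\eps$, whereas the experiments in \cite{ADP} start from an antikink at moderate $\eps$. We exclude a discrete set of frequencies. Each generation contains infinitely many windows, but we do not prove that there are infinitely many generations.

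\subsection{Notation}
We write $\C_+=\{\im k>0\}$, denote the Pauli matrices by $\sigma_j$, and set $J=-i\sigma_2$. For a function of $k\in\C_+$ we let $f^\sharp(k)=f(-1/k)$. The set of analytic functions $\psi:\C_+\to\C^2$ with $|\psi|\le1$ and $\psi(-\bar k)=\overline{\psi(k)}$ is denoted by $\mathcal H$. Distances between analytic functions refer to a metric for locally uniform convergence, so that $\mathcal H$ is compact. The frequency $\omega\in(0,1)$ is fixed, and
\[
\beta=\sqrt{1-\omega^2},\qquad k_0=\omega+i\beta .
\]
Unless stated otherwise, the positive constants $C$ and $c$ depend only on $\omega$ and may change from line to line.

\section{Background}

\subsection{Lax pair}
As in \cite{HL}, we use the Lax pair
\[
\mu_x+\tfrac i4\big(k-\tfrac1k\big)[\sigma_3,\mu]=Q(k)\mu,\qquad
\mu_t+\tfrac i4\big(k+\tfrac1k\big)[\sigma_3,\mu]=Q(-k)\mu,
\]
where $Q(k)=-\frac i4(u_x+u_t)\sigma_2+\frac{i}{4k}(\sigma_1\sin u+\sigma_3(\cos u-1))$. Put
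\[
\Omega(k)=\frac12\Big(k+\frac1k\Big),\qquad \Lambda(k)=\frac1{2i}\Big(k-\frac1k\Big),\qquad \cc=\cos\frac u4,\qquad \sn=\sin\frac u4 .
\]
Then $\Omega^2+\Lambda^2=1$, $\Omega^\sharp=-\Omega$, and $\Lambda^\sharp=\Lambda$. At $k=e^{i\vartheta}$ we have $\Omega=\cos\vartheta$ and $\Lambda=\sin\vartheta$. In $\C_+$, $\re\Lambda$ is positive and $\im\Omega$ has the sign of $|k|-1$. If $[\mu]_2$ is the second column of $\mu$, then $\Psi=e^{-uJ/4}[\mu]_2$ solves
\begin{equation}\label{lax}
\Psi_x=\begin{pmatrix}\Lambda\cc^2& i\Omega\sn\cc-\frac{u_t}4\\ i\Omega\sn\cc+\frac{u_t}4&\Lambda\sn^2\end{pmatrix}\Psi,\qquad
\Psi_t=\begin{pmatrix}-i\Omega\cc^2&-\Lambda\sn\cc-\frac{u_x}4\\ -\Lambda\sn\cc+\frac{u_x}4&-i\Omega\sn^2\end{pmatrix}\Psi .
\end{equation}

\subsection{Spectral functions}
Let $(u_0,u_1)\in H^1\times L^2$ be real data on $[0,\infty)$ with $(1+x)(|u_0|+|u_{0x}|+|u_1|)\in L^1$. By \cite[Theorem 3.1]{HL}, the $x$-part has a solution $X$ whose second column is analytic in $k\in\C_+$, tends to $(0,1)^T$ as $x\to\infty$, and is conjugated by $k\mapsto-\bar k$. It is given by a Volterra series, so it depends continuously on the data in $W^{1,1}\times L^1$. From now on $\Psi=e^{-u_0J/4}[X]_2$. Define
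\[
[X(0,k)]_2=\begin{pmatrix}b\\a\end{pmatrix}=e^{u_0(0)J/2}\begin{pmatrix}\hat b\\ \hat a\end{pmatrix},\qquad
E_\pm=\int_0^\infty\Big(\frac{(u_{0x}\pm u_1)^2}2+1-\cos u_0\Big)dx .
\]
The energy is $E=\frac12(E_++E_-)$. For smooth, rapidly decaying data, \cite[Theorem 5.1 and (5.1)--(5.2)]{HL} gives
\begin{equation}\label{aexp}
a(iy)=1-\frac{E_+}{4y}+O(y^{-2})\quad(y\to\infty),\qquad
\hat a(iy)=1-\frac{E_-y}{4}+O(y^2)\quad(y\to0).
\end{equation}

\begin{lemma}[Properties of $a$ and $\hat a$]\label{alem}\
\begin{enumerate}[$(a)$]
\item $0\le\partial_x\log|\Psi|\le\re\Lambda$ for $k\in\C_+$. In particular, $0<|\Psi|\le1$.
\item For $y>0$, $|(b,a)(iy)-(0,1)|^2\le E/y$ and $|(\hat b,\hat a)(iy)-(0,1)|^2\le Ey$.
\item If $a(k_1)=\hat a(k_2)=0$, where $k_1,k_2\in\C_+\setminus i\R$, then $E\ge8\im k_1+8|k_2|^{-2}\im k_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first matrix in \eqref{lax} is $-\frac{ik}2\mathsf P_-+\frac i{2k}\mathsf P_++\frac{u_t}4J$, where $\mathsf P_\pm$ is the orthogonal projection onto $(\cc,\pm\sn)^T$. Its Hermitian part lies between $0$ and $\re\Lambda$, which gives $(a)$.

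By approximation and Hurwitz's theorem, it suffices to prove $(b)$ and $(c)$ for smooth, rapidly decaying data. The function $\Phi=(1-a)/(1+a)$ has nonnegative real part and is real on $i\R_+$. By Harnack's inequality $y\Phi(iy)$ is nondecreasing, and by \eqref{aexp} it tends to $E_+/8$. Hence $|(b,a)-(0,1)|^2\le2(1-a)\le E_+/(2y)\le E/y$ at $k=iy$. The estimate for $\hat a$ is symmetric.

If $a(k_1)=0$, then also $a(-\bar k_1)=0$. Division by the two Blaschke factors gives $|a(iy)|\le|iy-k_1|^2/|iy+k_1|^2$. Letting $y\to\infty$ we find $E_+\ge16\im k_1$. In the same way, $E_-\ge16|k_2|^{-2}\im k_2$.
\end{proof}

\subsection{The initial data}
The operator $1-\partial_x^2$ with the Robin condition is positive and self-adjoint with form domain $H^1$, and $u\mapsto u-\sin u$ is Lipschitz on $L^2$. So \eqref{sg} generates a continuous global flow on $H^1\times L^2$. It conserves
\[
\int_0^\infty e\,dx+\frac\eps2u(0,t)^2,\qquad e=\frac12(u_t^2+u_x^2)+1-\cos u .
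\]

The standing breather is $u^b=4\arctan z$, with $z=\frac\beta\omega\cos(\omega t+\alpha)/\cosh\beta x$. Substitution in \eqref{lax} shows that its eigenfunction is
\begin{equation}\label{Psib}
\Psi=\frac{\cos(u^b/4)}{\Lambda+\beta}\begin{pmatrix}z_t-i\Omega z\\ \Lambda+\beta\tanh\beta x\end{pmatrix}.
\end{equation}
Let $x_0>0$, $\alpha\in\R$, $0\le v\le\sqrt\eps$, and $\gamma=(1-v^2)^{-1/2}$. \emph{Throughout the paper, $u$ is the solution of \eqref{sg} whose data at $t=0$ are those of the incoming breather}
\begin{equation}\label{data}
u^b\big(\gamma(x-x_0+vt),\ \gamma(t+vx)\big),\qquad x\ge0 .
\end{equation}
This breather has energy $16\beta\gamma$ on the line. Its eigenfunction is obtained from \eqref{Psib} by the same change of variables, with $k$ replaced by $k/\ell$, where $\ell=\gamma(1+v)$.

For $x\ge t$ the solution $u$ coincides with \eqref{data}. Thus $\Psi$ is defined at each time, and we set
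\[
g(t)=u(0,t),\qquad \psi(t,k)=\Psi(0,t,k).
\]
Then $\psi(t)\in\mathcal H$ is continuous in $(v,\alpha,t)$. It satisfies the second equation in \eqref{lax} at $x=0$, with $u=g$ and $u_x=\eps g$. For $H^2\times H^1$ data that obey the boundary condition and agree with \eqref{data} for $x\ge1$, this is the compatibility of the Lax pair. The present case follows by approximation, since the coefficients involve only $g$. Along the boundary, $\cc$ and $\sn$ stand for $\cos(g/4)$ and $\sin(g/4)$. Lemma \ref{alem}$(b)$ reads
\begin{equation}\label{readg}
|\psi(t,iy)-(\sn,\cc)^T|^2\le C/y .
\end{equation}

Let
\[
P(k)=\frac{\Lambda(k)-\beta}{\Lambda(k)+\beta},\qquad \nu_\infty=\begin{pmatrix}0\\P\end{pmatrix}.
\]
The function $P$ is a Blaschke product with simple zeros at $k_0$ and $-\bar k_0$. If $\psi$ is close to $\nu_\infty$, then $\psi_2$ has a single zero near $k_0$. We call it $\kappa$ and put
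\[
\rho=\psi_1(\kappa),\qquad w=\im\Omega(\kappa).
\]
By Lemma \ref{alem}$(a)$, $\rho\ne0$ for the states $\psi(t)$. Roughly, $\log(1/|\rho|)$ measures the distance of the breather from the boundary, $\arg\rho$ is its phase, and $w$ measures its speed toward the boundary. By \eqref{Psib}, as $x_0\to\infty$,
\begin{equation}\label{init}
\psi(0,k)\to\begin{pmatrix}0\\P(k/\ell)\end{pmatrix},\qquad \kappa(0)\to\ell k_0,\qquad e^{i\alpha+\beta\gamma x_0}\rho(0)\to-i,
\end{equation}
uniformly in $v$ and $\alpha$.

\section{Spectral analysis of the $t$-part}

We separate the Robin condition into an integrable part and a remainder. Let
\[
F(g)=\frac{g^2}2-4\Big(1-\cos\frac g2\Big),\qquad f(t)=\frac\eps4F'(g(t)).
\]
Then $\eps g/4=\eps\sn\cc+f$ and $|f|\le\eps|g|^3/96$. The $t$-part becomes
\begin{equation}\label{tpart}
\psi_t=\begin{pmatrix}-i\Omega\cc^2&-(\Lambda+\eps)\sn\cc\\-(\Lambda-\eps)\sn\cc&-i\Omega\sn^2\end{pmatrix}\psi+fJ\psi .
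\end{equation}
For $\psi\in\mathcal H$ define
\[
\Delta[\psi]=\psi_2\psi_2^\sharp-r\,\psi_1\psi_1^\sharp,\qquad \Pi[\psi]=\psi_1\psi_2^\sharp+\psi_2\psi_1^\sharp,\qquad r=\frac{\Lambda-\eps}{\Lambda+\eps},
\]
and let $k_\eps=e^{i\vartheta_\eps}$ with $\vartheta_\eps=\arcsin\eps$.

\begin{theorem}[Evolution identities]\label{tth}
For $\psi\in\mathcal H$ we have $|\Delta|\le1$ and $|\Pi|\le1$ in $\C_+$, and $\Delta=|\psi_2|^2-r|\psi_1|^2$ on the unit circle. Along the solution, the following hold wherever the denominators are nonzero:
\begin{enumerate}[$(a)$]
\item $\partial_t\Delta=f\,\partial_\xi\Delta[e^{\xi J}\psi]\big|_{\xi=0}=(1+r)f\,\Pi$. In particular, $|\partial_t\Delta|\le2|f|$.
\item $\displaystyle\partial_t\log\frac{\psi_2^\sharp}{\psi_1}=i\Omega+\frac{(\Lambda+\eps)\sn\cc\,\Delta+f(\psi_1\psi_1^\sharp+\psi_2\psi_2^\sharp)}{\psi_1\psi_2^\sharp}$.
\item $\displaystyle\partial_t\arg\psi_2(t,k_\eps)=-\sqrt{1-\eps^2}\,\sin^2\frac g4+f\,\im\frac{\psi_1(t,k_\eps)}{\psi_2(t,k_\eps)}$.
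\end{enumerate}
\end{theorem}

\begin{proof}
Since $\re\Lambda>0$, we have $|r|\le1$, and the bounds follow from the Cauchy--Schwarz inequality. On the unit circle, $-1/k=-\bar k$, so $\psi^\sharp=\bar\psi$.

The function $\psi^\sharp$ solves \eqref{tpart} with $\Omega$ replaced by $-\Omega$. Hence the diagonal entries in \eqref{tpart} do not contribute to $\partial_t\Delta$. The off-diagonal entries contribute $\sn\cc\,(r(\Lambda+\eps)-(\Lambda-\eps))\Pi=0$. Only the term $fJ\psi$ remains, which gives $(a)$. Part $(b)$ is the difference of the equations for $\log\psi_2^\sharp$ and $\log\psi_1$. Part $(c)$ is the second row of \eqref{tpart} at the point where $\Lambda=\eps$.
\end{proof}

\section{Collisions in the Neumann limit}

As $\eps\to0$, the function $\Delta$ will stay close to $P^2$. We therefore determine all states with $\psi_2\psi_2^\sharp-\psi_1\psi_1^\sharp=P^2$. Let $\K$ be the compact set of functions
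\begin{equation}\label{nu}
\nu=\frac1{(\Lambda+\beta)^2}\begin{pmatrix}\Lambda\,(p_1-i\sn\Omega)\\ \cc\Lambda^2+p_2-iq\Omega\end{pmatrix},
\end{equation}
where $\cc,\sn,p_1,p_2,q$ are real parameters such that $\cc+p_2>0$ and
\begin{equation}\label{constr}
\cc^2+\sn^2=1,\qquad p_2^2+q^2=\beta^4,\qquad(\cc+p_2)^2=p_1^2+\omega^4 .
\end{equation}
The sets $\K$ and $-\K$ are disjoint, and $\nu_\infty\in\K$. For any $\psi$ with $\psi_1\psi_2^\sharp\ne0$ at $k_0$, define
\begin{equation}\label{coords}
\varphi=\arg\frac{\psi_2^\sharp}{\psi_1}\bigg|_{k=k_0}\in\R/2\pi\mathbb Z,\qquad
\tau=\im\frac{d}{d\Omega}\log\frac{\psi_2^\sharp}{\psi_1}\bigg|_{k=k_0}.
\end{equation}
Finally, let
\begin{equation}\label{pulse}
\begin{aligned}
Z(\tau,\varphi)&=\omega\beta^2\tau-\beta\sin\varphi+i\omega(1-\beta\cos\varphi),\\
\pg(\tau,\varphi)&=4\arg Z(\tau,\varphi)-4\arg Z(\tau,\varphi+\pi),
\end{aligned}
\end{equation}
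with arguments in $(0,\pi)$. We refer to $t\mapsto\pg(t,\varphi_0+\omega t)$ as a \emph{pulse}. It is the boundary signal of one collision in the limit $\eps\to0$.

\begin{theorem}[Limiting states]\label{Kth}\
\begin{enumerate}[$(a)$]
\item If $\nu\in\mathcal H$ and $\nu_2\nu_2^\sharp-\nu_1\nu_1^\sharp=P^2$, then $\nu\in\K\cup(-\K)$. On $\K$ we have $\cc>-1$, and $\nu(iy)\to(\sn,\cc)^T$ as $y\to\infty$.
\item On $\K\setminus\{\nu_\infty\}$ we have $|\nu_1(k_0)|=|\nu_2(k_0)|\ne0$, and $(\tau,\varphi)$ maps this set homeomorphically onto $\R\times\R/2\pi\mathbb Z$. The inverse map $\nu(\tau,\varphi)$ satisfies
\[
\cc+i\sn=e^{i\pg/4},\qquad \Pi[\nu](k_0)=-\frac{\omega^2}{16\beta^3}\,\partial_\tau\pg .
\]
\item As $|\tau|\to\infty$, the functions $\pg$, $\partial_\tau\pg$, $\partial_\varphi\pg$, and $\nu-\nu_\infty$ are $O(1/|\tau|)$. Moreover, $w$ has the sign of $-\tau$, and
\[
\rho=\frac{i\omega e^{-i\varphi}}{2\beta^2\tau}\big(1+O(1/|\tau|)\big).
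\]
\end{enumerate}
\end{theorem}

\begin{proof}
$(a)$ Since $|P|=1$ on $\R$, equality holds in the Cauchy--Schwarz inequality for the boundary values. So $(-\nu_1^\sharp,\nu_2^\sharp)=P^2(\bar\nu_1,\bar\nu_2)$ a.e.\ on $\R$. Put $n=(\Lambda+\beta)^2\nu$. Using $\overline{\nu(k)}=\nu(-k)$ and $\Lambda(-k)=-\Lambda(k)$, we obtain
\[
n_1(1/k)=-n_1(k),\qquad n_2(1/k)=n_2(k)\qquad\text{for a.e. }k\in\R .
\]
By Morera's theorem these relations continue $n$ analytically to $\C\setminus\{0\}$, with $|n|\le C(|k|+1/|k|)^2$. Thus $n_2$ is a polynomial in $\Omega$ of degree at most two, and $n_1/\Lambda$ is one of degree at most one. As $n$ is real on $i\R_+$, we get \eqref{nu} with real parameters.

Comparing coefficients shows that $n_2n_2^\sharp-n_1n_1^\sharp=(\Lambda^2-\beta^2)^2$ is equivalent to \eqref{constr}. On $\K$, \eqref{constr} gives $\cc\ge\omega^2-\beta^2>-1$. The limit at $i\infty$ is read off from \eqref{nu}.

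$(b)$ If $\nu\in\K$ and $\nu_1(k_0)=0$, then $p_1=\sn=0$, and \eqref{constr} forces $\nu=\nu_\infty$. Otherwise, since $|\nu_2|^2-|\nu_1|^2=P^2$ on the unit circle, we have along the circle
\begin{equation}\label{interp}
\cc(1-\Omega^2)+p_2+iq\Omega=e^{i\varphi+i\tau(\Omega-\omega)}\sqrt{1-\Omega^2}\,(p_1-i\sn\Omega)+O((\Omega-\omega)^2).
\end{equation}
Set $\zeta=\omega\beta^2\tau$. The values at $\Omega=\omega$ give
\[
\beta^2\cc+p_2=\beta(p_1\cos\varphi+\omega\sn\sin\varphi),\qquad \omega q=\beta(p_1\sin\varphi-\omega\sn\cos\varphi).
\]
Differentiating the imaginary part divided by $\Omega$, and then the real part, gives
\begin{align*}
0&=p_1(\zeta\cos\varphi-\sin\varphi)+\omega\sn\,(\omega^2\cos\varphi+\zeta\sin\varphi),\\
2\omega^2\beta\,\cc&=p_1(\omega^2\cos\varphi+\zeta\sin\varphi)-\omega\sn\,\big((\beta^2-\omega^2)\sin\varphi+\zeta\cos\varphi\big).
\end{align*}
The two coefficients in the first of these equations never vanish together. So the four linear equations determine the parameters up to a common factor. Let
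\[
D=Z(\tau,\varphi)\overline{Z(\tau,\varphi+\pi)}=\zeta^2+\omega^4-\beta^4\sin^2\varphi+2i\omega\beta(\sin\varphi-\zeta\cos\varphi).
\]
Up to sign, the solution with $\cc^2+\sn^2=1$ is
\begin{equation}\label{sol}
\begin{gathered}
\cc+i\sn=\frac D{|D|},\qquad p_1=\frac{2\omega^2\beta(\omega^2\cos\varphi+\zeta\sin\varphi)}{|D|},\\
q=\frac{2\omega\beta^2(\zeta-\beta^2\sin\varphi\cos\varphi)}{|D|},\qquad
p_2=\frac{2\omega^2\beta^2(\omega^2\cos^2\varphi+\sin^2\varphi)}{|D|}-\beta^2\cc .
\end{gathered}
\end{equation}

Conversely, define $\nu$ by \eqref{sol} for any $(\tau,\varphi)$. Then \eqref{interp} holds, so $n_2n_2^\sharp-n_1n_1^\sharp$ is a monic quadratic in $\Lambda^2$ with a double zero at $\beta^2$. Hence $\nu\in\K\cup(-\K)$. This $\nu$ is continuous on the connected cylinder and tends to $\nu_\infty$ at its ends, so it lies in $\K$. This proves that \eqref{sol} is the inverse of \eqref{coords}.

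From \eqref{sol},
\begin{equation}\label{nu1}
\nu_1(k_0)=\frac{\omega^2}{2|D|}\big(\omega^2\cos\varphi-i\sin\varphi+i\zeta e^{-i\varphi}\big).
\end{equation}
With $K=(\omega^4-\beta^4\sin^2\varphi-\zeta^2)\cos\varphi+2\zeta\sin\varphi$, it follows that
\[
\Pi[\nu](k_0)=2\re\big(e^{i\varphi}\nu_1(k_0)^2\big)=\frac{\omega^4K}{2|D|^2},\qquad
\partial_\tau\pg=4\im\frac{\partial_\tau D}D=-\frac{8\omega^2\beta^3K}{|D|^2}.
\]

$(c)$ The bounds follow from \eqref{sol}. The zero $\kappa$ solves $\cc\,\Omega^2+iq\Omega=\cc+p_2$, so $w=-q/(2\cc)$, and $q$ has the sign of $\tau$. Since $\kappa-k_0$, $p_1$, and $\sn$ are $O(1/|\tau|)$, we have $\rho=\nu_1(k_0)+O(\tau^{-2})$. Now use \eqref{nu1}.
\end{proof}

The first-order effect of the boundary during a collision is measured by the Melnikov function
\begin{equation}\label{Mdef}
M(\varphi_0)=\frac12\int_\R F'(\pg)\,\Pi[\nu](k_0)\Big|_{(\tau,\varphi)=(t,\varphi_0+\omega t)}dt .
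\end{equation}

\begin{theorem}[The Melnikov function]\label{Mth}
There is a set $\mathcal Z\subset(0,1)$, with no accumulation point in $[0,1)$, such that $M$ takes both positive and negative values whenever $\omega\notin\mathcal Z$.
\end{theorem}

\begin{proof}
Let $L(\varphi_0)=\int_\R F(\pg(t,\varphi_0+\omega t))\,dt$. Along a pulse, $d/dt=\partial_\tau+\omega\partial_\varphi$. So Theorem \ref{Kth}$(b)$ gives $M=\omega^3L'/(32\beta^3)$. Since $L$ is periodic, it suffices to show that $L(\pi/2)\ne L(0)$.

In the variable $S=\omega t$ we have $\omega L=\int_\R F(\pg)\,dS$, and
\[
Z=\beta^2S-\beta\sin(S+\varphi_0)+i\omega\big(1-\beta\cos(S+\varphi_0)\big).
\]
Here $\pg$ extends analytically to complex $\omega$ near each point of $(0,1)$, and the extension is uniformly $O((1+|S|)^{-1})$. Hence $\omega(L(\pi/2)-L(0))$ is real analytic in $\omega\in(0,1)$.

As $\omega\to0$, the same bound on $\pg$ holds uniformly. For a.e.\ $S$, $\arg Z$ tends to $\pi$ if $S<\sin(S+\varphi_0)$ and to $0$ otherwise. For $\varphi_0=0$ this gives $\pg\to0$, because $S-\sin S$ and $S+\sin S$ have the same sign. For $\varphi_0=\pi/2$ it gives $\pg\to4\pi$ on $|S|<S_*$ and $\pg\to0$ on $|S|>S_*$, where $S_*=\cos S_*$. By dominated convergence,
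\[
\omega\big(L(\pi/2)-L(0)\big)\to2S_*F(4\pi)=16\pi^2S_*>0 .
\]
We take $\mathcal Z$ to be the zero set of this analytic function.
\end{proof}

\section{Collisions and flights}

Fix a small closed disc $D_0$ centered at $k_0$ in the open first quadrant, and let $\Gamma_0=D_0\cap\{|k|=1\}$. The quantity
\[
h(t)=\min_{k\in\Gamma_0}\Delta[\psi(t)](k)
\]
plays the role of the translational energy of the breather, including its attraction to the boundary.

The parameters are chosen in this order: first a large number $R$, then a small $\eps$, and then $x_0\ge x_*(\eps)$ with $x_*(\eps)$ large. We write $o(1)$ for quantities that tend to zero as $\eps\to0$ with $R$ fixed, uniformly in $v$, $\alpha$, $x_0$, and the times considered. By \eqref{init} we may assume that
\begin{equation}\label{h0}
cv^2-\eps^2\le h(0)\le Cv^2+\eps^2 .
\end{equation}

\begin{theorem}[Separatrix map]\label{mapth}
For each large $R$ there is $c_R>0$ such that the following holds for small $\eps$, with $N=\lfloor c_R\eps^{-1/2}\rfloor$. The time axis splits into alternating \emph{flights} $[0,t_1]$, $[t_1',t_2],\dots$ and \emph{collisions} $[t_1,t_1']$, $[t_2,t_2'],\dots$. The sequence ends either with an infinite flight or with the collision $[t_{N+1},t_{N+1}']$, after which nothing is asserted.
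\begin{enumerate}[$(a)$]
\item Let $T_n=t_n+R$ and $\varphi_n=\varphi(t_n)+\omega R$. Then $t_n'-t_n=2R+o(1)$. During the $n$th collision, $g(t)=\pg(t-T_n,\varphi_n+\omega(t-T_n))+o(1)$, and
\[
|h(t_n')-h(t_n)-\eps M(\varphi_n)|\le C\eps/R .
\]
\item During a flight, $|g|+|\kappa-k_0|\le C/R$. Whatever the length of the flight, $\int g^2dt\le C$ over it, and the total variation of $h$ is at most $C\eps/R$.
\item During a flight,
\[
\frac{\dot\rho}\rho=-i\Omega(\kappa)+O(|g|),\qquad h\le Cw^2,\qquad w^2\le C\big(\max(h,0)+|\rho|^2\big).
\]
\item We have $w(t_n)>0>w(t_n')$ and $|\rho(t_n)|\ge c/R$. Modulo $2\pi$, the number $\varphi(t_n)+\arg\rho(t_n)$ is within $\pi/4$ of $-\pi/2$.
\item If a flight is infinite, then $g(t)\to0$ and $\lim_{t\to\infty}h(t)\ge0$.
\item The set of $v$ for which the $n$th collision occurs is relatively open. On it, $t_n$ and $t_n'$ are continuous, and $t_n\to\infty$ at its relative boundary.
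\end{enumerate}
\end{theorem}

We prove the theorem in several steps. Call a time $t$ \emph{admissible} if
\begin{equation}\label{adm}
\int_0^t|f|\,dt'\le\sigma\sqrt\eps,
\end{equation}
where the constant $\sigma\in(0,1)$ will be fixed in Lemma \ref{thresh}. The lemmas below concern admissible times only.

\begin{lemma}\label{close}
We have $\Delta[\psi(t)]=P^2+o(1)$ locally uniformly. There is $\nu\in\K$ within distance $o(1)$ of $\psi(t)$, and $g(t)=4\arg(\cc+i\sn)+o(1)$, where $\cc,\sn$ are the parameters of $\nu$ and the argument lies in $(-\pi,\pi)$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{init}, \eqref{adm}, and Theorem \ref{tth}$(a)$. Since $r\to1$ and $\mathcal H$ is compact, Theorem \ref{Kth}$(a)$ shows that $\psi(t)$ is within $o(1)$ of $\K\cup(-\K)$. It starts near $\K$ and is continuous in $t$, so it stays near $\K$. By \eqref{readg}, $e^{ig/4}$ is within $o(1)$ of the parameter $\cc+i\sn$ of $\nu$. This number stays away from $-1$ and $g(0)$ is small, which fixes the branch.
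\end{proof}

The next lemma is the main estimate. The point $k_\eps$ is at distance about $\eps$ from the real axis, so the amount of radiation must be shown to be a small fraction of $\eps$. The direct bound on $\partial_t\Delta$ is too weak for this, and we use that the amount of radiation vanishes quadratically.

\begin{lemma}\label{thresh}
There are $\sigma>0$ and $\vartheta_1\in(0,\arg k_0)$, depending only on $\omega$, such that
\[
|\psi_2(t,e^{i\vartheta})|^2\ge\frac12\quad\text{for }\vartheta_\eps\le\vartheta\le\vartheta_1,\qquad
\int_{\vartheta_\eps}^{\vartheta_1}\big|\partial_\vartheta\log\psi_2(t,e^{i\vartheta})\big|\,d\vartheta\le C .
\]
\end{lemma}

\begin{proof}
Suppose $\Delta$ is analytic and bounded by $1$ in $\C_+$, satisfies $\Delta(-\bar k)=\overline{\Delta(k)}$, and is close to $P^2$. Then it has exactly two zeros $k_1,k_2$ in $D_0$. Let
\[
\mathcal B(k)=\prod_{j=1}^2\frac{(k-k_j)(k+\bar k_j)}{(k-\bar k_j)(k+k_j)},\qquad \eta(\Delta)=1-\frac{\Delta(i)}{\mathcal B(i)} .
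\]
Since $|\Delta/\mathcal B|\le1$ and both functions are real at $i$, we have $\eta\ge0$. Moreover,
\[
\log\mathcal B(i)=2\re\frac1{2\pi i}\oint_{\partial D_0}\log\Big(\frac{i-k}{i+k}\Big)\frac{\Delta'(k)}{\Delta(k)}\,dk .
\]
So $\eta$ depends smoothly on $\Delta$, even when $k_1$ and $k_2$ coincide.

For real $\xi$ we have $e^{\xi J}\psi(t)\in\mathcal H$, and $\Delta[e^{\xi J}\psi(t)]$ is close to $P^2$ for $|\xi|\le\xi_0$, with $\xi_0>0$ fixed. Thus $\eta_t(\xi)=\eta(\Delta[e^{\xi J}\psi(t)])$ satisfies $0\le\eta_t\le1$ and $|\eta_t''|\le C$ on $[-\xi_0,\xi_0]$. Taylor's formula at $\xi=\pm\xi_0\sqrt{\eta_t(0)}$ gives $|\eta_t'(0)|\le C\sqrt{\eta_t(0)}$. (If $\eta_t(0)=0$, then $\xi=0$ is a minimum and the inequality is clear.)

Write $\eta(t)=\eta_t(0)$. By Theorem \ref{tth}$(a)$, $|\dot\eta|\le C|f|\sqrt\eta$. By \eqref{init}, $\Delta[\psi(0)]$ tends to a Blaschke product of degree four as $x_0\to\infty$, so we may assume $\eta(0)\le\eps^2$. Hence
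\[
\eta(t)\le\Big(\eps+C\int_0^t|f|\,dt'\Big)^2\le C(\sigma^2+\eps)\,\eps .
\]

The hyperbolic distance from $i$ to $e^{i\vartheta}$ is $\log\cot(\vartheta/2)$. The Schwarz--Pick lemma therefore gives $1-|(\Delta/\mathcal B)(e^{i\vartheta})|\le4\eta/\vartheta$ for $0<\vartheta\le\pi/2$. Also $1-|\mathcal B(e^{i\vartheta})|\le C\vartheta$. Consequently
\[
|\Delta(e^{i\vartheta})|\ge1-C\vartheta-4\eta/\vartheta .
\]
As $\vartheta_\eps\ge\eps$, the right-hand side is at least $\frac12$ on $[\vartheta_\eps,\vartheta_1]$ if $\sigma$ and $\vartheta_1$ are small. On this arc $\Delta$ is real, and it is positive at $e^{i\vartheta_1}$ by Lemma \ref{close}. Since $r\ge0$ there,
\[
|\psi_2|^2\ge\Delta\ge1-C\vartheta-4\eta/\vartheta\ge\tfrac12 .
\]
Applying the Schwarz--Pick lemma to $\psi_2$, we get
\[
|\partial_k\psi_2(e^{i\vartheta})|\le\frac{1-|\psi_2|^2}{2\sin\vartheta}\le C\Big(1+\frac\eta{\vartheta^2}\Big).
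\]
The integral of the last expression over $[\vartheta_\eps,\vartheta_1]$ is at most $C(1+\eta/\eps)\le C$.
\end{proof}

We now define the collisions. Let $\varrho>0$ be half the minimum of $|\nu_1(k_0)|$ over $\{\nu(\tau,\varphi):|\tau|\le R+1\}$. If $|\psi_1(t,k_0)|\ge\varrho$, then $\psi(t)$ is within $o(1)$ of a fixed compact subset of $\K\setminus\{\nu_\infty\}$. Its coordinates \eqref{coords} are then defined, and $\psi(t)$ is within $o(1)$ of $\nu(\tau,\varphi)$. We say that $t$ belongs to a collision if
\[
|\psi_1(t,k_0)|\ge\varrho\quad\text{and}\quad|\tau(t)|\le R .
\]
At such times $|\psi_1(t,k_0)|>\frac32\varrho$, so a collision can begin or end only where $|\tau|=R$. The flights are the closures of the remaining intervals, and $t=0$ belongs to a flight.

\begin{lemma}\label{coll}
Properties $(a)$ and $(d)$ hold, and $\int|f|\,dt\le CR\eps$ over each collision.
\end{lemma}

\begin{proof}
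Apply Theorem \ref{tth}$(b)$ near $k_0$. The denominator is bounded below, $f=O(\eps)$, and both $\Delta$ and $\partial_k\Delta$ are $o(1)$ at $k_0$, since $P^2$ has a double zero there. Hence, during and near a collision,
\begin{equation}\label{linear}
\dot\tau=1+o(1),\qquad\dot\varphi=\omega+o(1).
\end{equation}
So $\tau$ increases from $-R$ at $t_n$ to $R$ at $t_n'$, and $\psi(t)$ follows $\nu(t-T_n,\varphi_n+\omega(t-T_n))$ with error $o(1)$. Lemma \ref{close} gives the formula for $g$, and hence the bound on $\int|f|$. Theorem \ref{Kth}$(c)$ gives $(d)$.

The function $h$ is Lipschitz. Wherever it is differentiable, $\dot h=(1+r)f\Pi$ evaluated at any point of $\Gamma_0$ where the minimum is attained. Such points are within $o(1)$ of $k_0$, because $P^2>0$ on $\Gamma_0\setminus\{k_0\}$. Thus
\[
\dot h=\frac\eps2\big(F'(\pg)\,\Pi[\nu](k_0)+o(1)\big).
\]
The part of the integral \eqref{Mdef} over $|t|>R$ is $O(R^{-2})$, and $(a)$ follows.
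\end{proof}

\begin{lemma}\label{flight}
Properties $(b)$, $(c)$, and $(e)$ hold, and $\int|f|\,dt\le C\eps/R$ over each flight.
\end{lemma}

\begin{proof}
During a flight, $\psi(t)$ is within $o(1)$ of $\{\nu_\infty\}\cup\{\nu(\tau,\varphi):|\tau|\ge R-1\}$. By Theorem \ref{Kth}$(c)$, $|g|\le C/R$, and $|\psi-\nu_\infty|\le C/R$ on any fixed compact set. In particular $|\kappa-k_0|\le C/R$.

At $e^{i\vartheta_1}$, the value of $\psi_2$ stays close to $P(e^{i\vartheta_1})\ne0$, so its argument remains in an interval of length $\pi$. By Lemma \ref{thresh}, a continuous branch of $\arg\psi_2(t,k_\eps)$ remains in an interval of length $C$ during the whole flight. On the other hand, Theorem \ref{tth}$(c)$ and Lemma \ref{thresh} give
\[
\partial_t\arg\psi_2(t,k_\eps)\le-\sqrt{1-\eps^2}\,\sin^2\frac g4+\eps|g|^3\le-\frac{g^2}{20}.
\]
Therefore $\int g^2dt\le C$. It follows that $\int|f|\,dt\le\eps\sup|g|\int g^2dt\le C\eps/R$. Since $|\dot h|\le2|f|$, this proves $(b)$.

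Differentiating $\psi_2(t,\kappa(t))=0$ and $\rho=\psi_1(t,\kappa(t))$ with the help of \eqref{tpart}, we find
\[
\dot\kappa=\frac{((\Lambda-\eps)\sn\cc-f)\,\rho}{\partial_k\psi_2},\qquad
\dot\rho=-i\Omega\cc^2\rho+\dot\kappa\,\partial_k\psi_1,
\]
with all functions evaluated at $\kappa$. This gives the first relation in $(c)$. On $D_0$,
\[
c|k-\kappa|\le|\psi_2|\le C|k-\kappa|,\qquad|\psi_1|\le|\rho|+\frac CR|k-\kappa| .
\]
On $\Gamma_0$ we have $0\le r\le1$, and the distance from $\kappa$ to $\Gamma_0$ is comparable to $|w|$. For large $R$ it follows that $cw^2-2|\rho|^2\le h\le Cw^2$. This proves $(c)$.

Suppose the flight is infinite, and let $|k|>1$. The first row of \eqref{tpart} reads $\partial_t\psi_1=-i\Omega\psi_1+O(|g|)$, with $\im\Omega>0$. Since $\psi_1$ is bounded and $g\in L^2$,
\[
|\psi_1(t,k)|\le C(k)\int_t^\infty e^{-(t'-t)\im\Omega}|g(t')|\,dt'\to0\qquad\text{as }t\to\infty .
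\]
By Vitali's theorem, $\psi_1\to0$ locally uniformly in $\C_+$. Then \eqref{readg} gives $g\to0$. The limit of $h$ exists by $(b)$, and it is nonnegative because $\Delta\ge-|\psi_1|^2$ on $\Gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mapth}]
If $t$ is admissible and $[0,t]$ meets at most $N+1$ collisions, then Lemmas \ref{coll} and \ref{flight} give
\[
\int_0^t|f|\,dt'\le C(N+2)R\,\eps\le\tfrac12\sigma\sqrt\eps,
\]
provided $c_R$ and $\eps$ are small. By continuity, \eqref{adm} cannot fail before the end of the $(N+1)$st collision. This proves $(a)$--$(e)$.

By \eqref{linear}, the levels $\tau=\pm R$ are crossed transversally, and $\psi$ is continuous in $(v,t)$. So each $t_n$ and $t_n'$ persists under a small change of $v$ and depends continuously on it. Conversely, a finite limit of initial times of collisions is again such a time, and these times are more than $R$ apart. This gives $(f)$.
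\end{proof}

\section{Resonance windows}

We state the main result in terms of the boundary value of the solution.

\begin{definition}
Let $\delta>0$. We say that $u$ \emph{bounces exactly $n$ times} if there are times $T_1<\dots<T_n$ with $T_{j+1}-T_j\ge1/\delta$, and phases $\varphi_1,\dots,\varphi_n$, such that
\[
\big|u(0,t)-\pg\big(t-T_j,\ \varphi_j+\omega(t-T_j)\big)\big|\le\delta\qquad\text{for all }t\ge0 .
\]
Here $\pg$ is given by \eqref{pulse}, and $T_j$ is the one among these times that is nearest to $t$.
\end{definition}

Every pulse has height at least $c$ and is bounded by $C/|t|$. So for small $\delta$, the number $n$ is determined by $u$.

\begin{theorem}[Hierarchy of resonance windows]\label{mainth}
Let $\omega\in(0,1)\setminus\mathcal Z$ and $\delta>0$. There are $c_0,\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, $N=\lfloor c_0\eps^{-1/2}\rfloor$, $x_0\ge x_*(\eps)$, and $\alpha\in\R$, and consider the solutions of \eqref{sg} with the data \eqref{data}.

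Then there are compact intervals $I_\bj\subset[0,\sqrt\eps]$ of initial speeds, indexed by the words $\bj=(j_1,\dots,j_{n-1})$ of positive integers with $1\le n\le N$, such that:
\begin{enumerate}[$(a)$]
\item $I_\bj$ contains a nonempty open interval $W_\bj$. For $v\in W_\bj$, the solution bounces exactly $n$ times and then escapes: $u(0,\cdot)\in L^2(0,\infty)$, $u(0,t)\to0$, and
\[
\liminf_{t\to\infty}\int_{c_0\sqrt\eps\,t}^\infty e\,dx\ge16\beta-\delta,
\]
while the total energy is at most $16\beta+\delta$.
\item If $n<N$, the intervals $I_{(\bj,j)}$, $j=1,2,\dots$, are pairwise disjoint and contained in $I_\bj$. They converge to a critical speed $v_\bj\in I_\bj$ that lies in none of them. For $v=v_\bj$, the solution bounces exactly $n$ times, $u(0,\cdot)\in L^2(0,\infty)$, and $u(0,t)\to0$.
\item The waiting time $T_{n+1}-T_n$ tends to infinity as $j\to\infty$, uniformly on $W_{(\bj,j)}$.
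\end{enumerate}
\end{theorem}

By Theorem \ref{Mth}, there is $m>0$ with $\max M\ge m$ and $\min M\le-m$. By \eqref{h0}, we can fix $c_1\in(0,1)$ so that
\begin{equation}\label{v1}
|h(0)|\le m\eps/5\qquad\text{for }0\le v\le v_1:=c_1\sqrt\eps .
\end{equation}
We apply Theorem \ref{mapth} with $R$ large in terms of $\omega$, $\delta$, $m$, and $c_1$. In particular, we may assume that $h$ changes by at most $m\eps/20$ during a flight, and that the error in Theorem \ref{mapth}$(a)$ is at most $m\eps/4$. If the flight following the $n$th collision is infinite, then $u$ bounces exactly $n$ times, $g\in L^2$, and $g\to0$, by Theorem \ref{mapth}$(a)$, $(b)$, and $(e)$.

Parts $(b)$ and $(c)$ of the same theorem show that, during a flight beginning at time $t'$,
\begin{equation}\label{rho}
-2\omega\le\partial_t\arg\rho\le-\frac\omega2,\qquad
\bigg|\log\Big|\frac{\rho(t)}{\rho(t')}\Big|-\int_{t'}^tw\,dt''\bigg|\le C\sqrt{t-t'} .
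\end{equation}
The second estimate uses $\int g^2dt\le C$ and the Cauchy--Schwarz inequality.

\begin{lemma}[Escape and return]\label{dich}
Let $n\le N$, and suppose that the $n$th collision occurs. If $h(t_n')<-m\eps/10$, then another collision follows. If $h(t_n')>m\eps/10$, then none follows, and the conclusions of Theorem \ref{mainth}$(a)$ hold.
\end{lemma}

\begin{proof}
In the first case $h\le-m\eps/20$ throughout the next flight, which is therefore finite by Theorem \ref{mapth}$(e)$.

In the second case $h\ge m\eps/20$ throughout the flight, so $|w|\ge c\sqrt\eps$. Since $w(t_n')<0$, we have $w\le-c\sqrt\eps$ as long as the flight lasts. A collision can begin only where $w>0$, so the flight is infinite. By \eqref{rho}, $|\rho(t)|\le e^{-c\sqrt\eps\,t}$ for large $t$.

Let $x=c_0\sqrt\eps\,t$ with $c_0$ small. Lemma \ref{alem}$(a)$ gives $|\Psi(x,t,\kappa(t))|\le|\rho(t)|e^{2x}\to0$. Let $a_t$ and $\hat a_t$ be the spectral functions of $(u,u_t)(\cdot,t)$ restricted to $[x,\infty)$. They are bounded by $1$, and their values at $\kappa(t)$ tend to zero. By Lemma \ref{alem}$(b)$, no subsequential limit of either of them vanishes identically. By Hurwitz's theorem, both have zeros whose distance from $\kappa(t)$ tends to zero. Lemma \ref{alem}$(c)$ and $|\kappa-k_0|\le C/R$ now yield
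\[
\liminf_{t\to\infty}\int_x^\infty e\,dx\ge16\beta-C/R .
\]
The conserved energy is at most $16\beta\gamma+o(1)$.
\end{proof}

Call a compact interval of speeds an \emph{$n$-interval} if the $n$th collision occurs for all of its points, $h(t_n')\ge m\eps/2$ at one endpoint, and $h(t_n')\le-m\eps/2$ at the other.

\begin{lemma}[Winding]\label{wind}
Suppose that on an interval $I$ the $n$th collision occurs and $|h(t_n)|\le m\eps/4$. If a continuous branch of $v\mapsto\arg\rho(t_n)$ varies by at least $3\pi$ on $I$, then $I$ contains an $n$-interval.
\end{lemma}

\begin{proof}
By Theorem \ref{mapth}$(d)$, a continuous branch of $\varphi_n$ varies by more than $2\pi$. So it passes through a maximum point and a minimum point of $M$. At these two speeds, Theorem \ref{mapth}$(a)$ gives $h(t_n')\ge m\eps/2$ and $h(t_n')\le-m\eps/2$, respectively.
\end{proof}

\begin{lemma}[The first generation]\label{first}
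The interval $[0,v_1]$ contains a $1$-interval.
\end{lemma}

\begin{proof}
By \eqref{v1}, $|h|\le m\eps/4$ during the first flight, for every $v\in[0,v_1]$.

Let $v=v_1$. By \eqref{h0}, $h\ge cv_1^2$ during this flight if $R$ is large. Since $w(0)>0$ by \eqref{init}, we have $w\ge cv_1$. From \eqref{init}, \eqref{rho}, and $|\rho|\le1$ we get $cv_1t-C\sqrt t\le2x_0$. So the first collision occurs, and for large $x_0$,
\[
t_1(v_1)\le\frac{Cx_0}{c_1\sqrt\eps}.
\]

Let $I$ be the component containing $v_1$ of the set of $v\in[0,v_1]$ for which the first collision occurs. We claim that $I$ contains a speed $v'$ with $t_1(v')\ge10\,t_1(v_1)$. If $I\ne[0,v_1]$, this follows from Theorem \ref{mapth}$(f)$.

Otherwise take $v'=0$. Then $h\le C\eps/R$ during the first flight. Let $t^*$ be the first time at which $|\rho|=\eps$; by Theorem \ref{mapth}$(d)$, $t^*<t_1$. Before $t^*$, Theorem \ref{mapth}$(c)$ gives $|w|\le C\sqrt{\eps/R}$. Hence \eqref{init} and \eqref{rho} imply
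\[
\beta x_0+\log\eps-1\le C\sqrt{\eps/R}\;t^*+C\sqrt{t^*}.
\]
For large $x_0$ this yields $t_1(0)\ge cx_0\sqrt{R/\eps}$, which exceeds $10\,t_1(v_1)$ when $R$ is large. The claim follows.

Choose a continuous branch of $\arg\rho$ on $\{(v,t):v\in I,\ 0\le t\le t_1(v)\}$. By \eqref{init}, it varies by less than $1$ along $t=0$. By \eqref{rho}, its values at $t=t_1$ for the speeds $v'$ and $v_1$ differ by at least
\[
\tfrac\omega2t_1(v')-2\omega t_1(v_1)-1\ge3\omega\,t_1(v_1)-1 .
\]
This exceeds $3\pi$ for large $x_0$, since \eqref{rho} and Theorem \ref{mapth}$(d)$ show that $t_1\to\infty$ as $x_0\to\infty$. Now apply Lemma \ref{wind}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainth}]
We construct $I_\bj$ as an $n$-interval by induction on $n$. Lemma \ref{first} supplies the interval for the empty word.

Suppose $I_\bj$ is an $n$-interval with $n\le N$. Near one of its endpoints, $h(t_n')>m\eps/10$. By Lemma \ref{dich}, this gives the window $W_\bj$, and $(a)$ follows.

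Now let $n<N$. At the other endpoint of $I_\bj$, the $(n+1)$st collision occurs, again by Lemma \ref{dich}. Let $I$ be the component containing that endpoint of the set of $v\in I_\bj$ for which the $(n+1)$st collision occurs. By Theorem \ref{mapth}$(f)$, $I$ is a half-open interval. Let $v_\bj$ be its missing endpoint.

For $v=v_\bj$, the flight after the $n$th collision is infinite. So the solution has the properties stated in $(b)$, and $h(t_n')\ge-m\eps/10$ by Lemma \ref{dich}. On $I$ we have $h(t_n')\le m\eps/10$ by the same lemma. By continuity, for $v\in I$ close to $v_\bj$,
\[
|h(t_n')|\le m\eps/5,\qquad\text{and hence}\qquad|h(t_{n+1})|\le m\eps/4 .
\]

The function $v\mapsto\rho(t_n')$ is continuous and nonzero on the compact interval $I_\bj$, so it has a bounded continuous argument. Extend this argument continuously along the following flight. As $v\to v_\bj$ in $I$, we have $t_{n+1}\to\infty$ while $t_n'$ stays bounded. By \eqref{rho},
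\[
\arg\rho(t_{n+1})\to-\infty .
\]
Therefore $I$ contains a sequence of disjoint compact intervals, converging to $v_\bj$, on each of which $\arg\rho(t_{n+1})$ varies by at least $3\pi$ and $|h(t_{n+1})|\le m\eps/4$. By Lemma \ref{wind}, the $j$th of them contains an $(n+1)$-interval, which we call $I_{(\bj,j)}$. This proves $(b)$, and $(c)$ holds because $t_{n+1}\to\infty$.
\end{proof}

\begin{corollary}[Discontinuity of the boundary value]\label{cor}
Under the assumptions of Theorem \ref{mainth}, consider the map $v\mapsto u(0,\cdot)$ on the set of speeds for which $u(0,\cdot)\in L^2(0,\infty)$. It is discontinuous at every $v_\bj$, both in $L^2(0,\infty)$ and in $L^\infty(0,\infty)$. The $(N-2)$th derived set of its set of discontinuities is nonempty.
\end{corollary}

\begin{proof}
At $v_\bj$, the boundary value belongs to $L^2$ and tends to zero. On $W_{(\bj,j)}$, it contains a pulse at a time that tends to infinity with $j$, and $W_{(\bj,j)}\to v_\bj$. This gives the discontinuity. If $\bj$ has length less than $N-2$, the points $v_{(\bj,j)}$ are distinct and converge to $v_\bj$. The last claim follows by induction.
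\end{proof}

\begin{remark}
The hierarchy also appears in the phase of the incoming breather. Fix $v=v_1$ and let $\alpha$ vary over $[0,4\pi]$. The first collision always occurs. By \eqref{init} and periodicity, $\arg\rho(t_1)$ changes by $4\pi$. Lemma \ref{wind} and the induction then apply with $\alpha$ in place of $v$.
\end{remark}

\begin{remark}
The Robin condition differs from the integrable condition $u_x=2\eps\sin(u/2)$ only at cubic order. For the latter, $f\equiv0$ and $h$ is constant, and the arguments above show that a breather with any fixed speed $0<v\le\sqrt\eps$ and large $x_0$ bounces exactly once. The windows are therefore produced entirely by the non-integrable part of the boundary condition.
\end{remark}

\end{document}
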